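# The Kuramoto transition beyond perturbation theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider N Kuramoto oscillators with independent Gaussian frequencies and uniformly random phases. We prove that at every coupling K the order parameter reaches the value predicted by Kuramoto in time O(log N) and stays there for a polynomially long time. For the kinetic equation we prove that the instability of incoherence saturates at the partially locked state for every K > K_c, and that all solutions with a density converge when K is close to K_c. Both results hold for a class of Gaussian mixtures. For every bounded frequency density g and K < 2/(π‖g‖_∞), we prove that every measure solution dephases, and that the infinite-time average of R² in the N-oscillator system is O(1/N), uniformly in the initial phases. The main tools are a nonlinear Plancherel identity and a new comparison principle.

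## 1. Introduction

The Kuramoto equation transports a probability measure $\mu_t$ on $\mathbb T\times\mathbb R$ along
$$\dot\theta=\omega+K\operatorname{Im}(z(t)e^{-i\theta}),\qquad z(t)=\int e^{i\theta}d\mu_t,\qquad K>0 .$$
It is globally well posed [L], and the frequency marginal $\nu$ is conserved. The system of $N$ oscillators is the case $\mu_t=N^{-1}\sum_j\delta_{(\theta_j(t),\omega_j)}$. Write
$$R=|z|,\qquad \bar R_T^2=\frac1T\int_0^TR^2\,dt .$$

For a bounded probability density $g$ put
$$K_c=\frac{2}{\pi\|g\|_\infty},\qquad \hat g(\tau)=\int e^{i\omega\tau}g\,d\omega,\qquad \Psi(b)=b\int_{-1}^1\sqrt{1-s^2}\,g(bs)\,ds .$$
Call $g$ *unimodal* if it is even, nonincreasing on $(0,\infty)$ and not constant on any interval $(0,\delta)$. Then $\Psi(b)/b$ decreases strictly from $1/K_c$ to $0$ on $(0,\infty)$. Let $r(K)=0$ for $K\le K_c$. For $K>K_c$ let $r(K)$ be the positive root of $r=\Psi(Kr)$.

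The *incoherent state* is $g/2\pi$. In the *partially locked state* $f_*$, oscillators with $|\omega|\le Kr$ sit at $\arcsin(\omega/Kr)$, and the others have density proportional to $|\omega-Kr\sin\theta|^{-1}$.

Kuramoto [K] predicted that $R(t)$ settles at $r(K)$ in a large population. Strogatz [S] singled out two problems left open by this prediction: stability, and its justification for finite $N$, where fluctuations of size $N^{-1/2}$ are expected.

### Previous results

**Below threshold.** Benedetto, Caglioti and Montemagno [BCM] proved exponential dephasing of analytic data for $K$ small depending on the datum. Small regular perturbations of incoherence are damped up to the linear threshold [C, D1, FGG]. The best global result is Dietert's [D1]: $R\in L^2$ for data of finite energy if $K<2/\int_0^\infty|\hat g|$. For unimodal $g$ this bound equals $K_c$ only when $\hat g\ge0$, as for the Gaussian. For the uniform density it is zero.

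**Above threshold.** The bifurcation is understood near incoherence and near $K_c$ [C, D1], and $f_*$ is locally stable [DFG, D2]. For Cauchy frequencies the Ott–Antonsen reduction gives an explicit ODE [OA, DF]. Morales and Poyato [MP] proved global convergence when $g$ is supported in $[-W,W]$ and $K\ge CW/R(0)^3$. To my knowledge, the outcome of the instability at a general $K>K_c$ was unknown for the Gaussian.

**Finite $N$.** The mean-field estimate [L] deteriorates exponentially in time. The long-time results I know concern very weak coupling, strong coupling [HR, BW, MP], or identical oscillators [KL]. The survey [DF] records that no rigorous results existed in the regime where coupling and disorder balance.

### New results

**Theorem 1 (global dephasing).** *Let $g$ be bounded and $K<K_c$. For every probability measure $\mu_0$ with marginal $g$,*
$$\int_0^\infty R^2\,dt\le\frac{2\log2}{K(1-K/K_c)} .$$
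*Moreover $R(t)\to0$, and $\mu_t\to g/2\pi$ weakly.*

*Suppose also that $\mu_0$ has a density $f_0$, holomorphic in a strip $|\operatorname{Im}\omega|<2a$, with $\sup_{|y|<2a}\iint|f_0(\theta,x+iy)|\,d\theta\,dx<\infty$. Then $R$ decays exponentially, so $\theta(t)-\omega t$ converges exponentially along every characteristic.*

The threshold is sharp for unimodal $g$, since $f_*$ exists for $K>K_c$.

**Theorem 2 (finite $N$, all times, all initial phases).** *Let $\omega_1,\dots,\omega_N$ be independent with bounded density $g$.*

*(a) Let $K<K_c$. There are a constant $C=C(K,g)$ and a function $Z_N$ of the frequencies, with $\mathbb EZ_N\le C$, such that for all initial phases and all $T>0$,*
$$\bar R_T^2\le \frac{Z_N}N+\frac CT .$$
*The order $1/N$ is optimal: $\liminf_{T\to\infty}\bar R_T^2\ge1/N$ for Lebesgue-almost all initial phases.*

*(b) Let $g$ be unimodal, $K>0$ and $\varepsilon>0$. There is $T_\varepsilon$ such that, with probability tending to $1$ as $N\to\infty$, we have $\bar R_T\le r(K)+\varepsilon$ for all $T\ge T_\varepsilon$ and all initial phases. The same bound holds for every kinetic solution with marginal $g$.*

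Let $\mathcal G$ be the class of densities
$$g(\omega)=\int_0^\infty\sqrt{\sigma/\pi}\;e^{-\sigma\omega^2}\,m(d\sigma),\qquad \int e^{a^2\sigma}m(d\sigma)<\infty\ \text{ for some }a>0,$$
where $m$ is a probability measure on $(0,\infty)$. It contains the Gaussian, Cauchy and Student densities.

Let $\mathcal P$ be the set of probability densities on $\mathbb T\times\mathbb R$ with marginal $g$, with the $L^1$ metric. Let $\mathcal I\subset\mathcal P$ be the set of data whose solutions converge weakly to $g/2\pi$.

**Theorem 3 (saturation).** *Let $g\in\mathcal G$.*

*(a) For every $K>K_c$ there is an open set $\mathcal L\subset\mathcal P$ of data for which*
$$R(t)\to r(K),\qquad f(t,\cdot+\arg z(t),\cdot)\to f_*\ \text{ weakly},$$
*such that $\mathcal I\cup\mathcal L$ is open and $\mathcal I\subset\partial\mathcal L$. In particular, near incoherence an open dense set of data converges to partial locking, and all other data return to incoherence.*

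*(b) There is $K_1>K_c$ such that $\mathcal I\cup\mathcal L=\mathcal P$ for $K_c<K<K_1$. At $K=K_c$ we have $\mathcal I=\mathcal P$.*

**Theorem 4 (Kuramoto's prediction for $N$ oscillators).** *Let $g\in\mathcal G$ have a finite moment of order $p\in(0,1]$, and let $0<\chi<p/(1+p)$. Let the pairs $(\theta_j(0),\omega_j)$ be independent with law $g/2\pi$. For every $K>0$ there is $C$ such that, for all $\varepsilon>0$,*
$$\mathbb P\Big(|R(t)-r(K)|\le\varepsilon\ \text{ for all }t\in[C\log N,\,N^\chi]\Big)\longrightarrow1 .$$

For Gaussian and Cauchy frequencies any $\chi<1/2$ is allowed.

I do not prove that $\mathcal I\cup\mathcal L=\mathcal P$ for all $K>K_c$. Nor do I obtain the $N^{-1/2}$ rate, or a matching infinite-time lower bound at finite $N$, above threshold.

**Sources of the ideas.** The Möbius structure of the flow comes from [WS, MMS], and continuation in $\omega$ from [OA]. Lemma 1(ii) is the nonlinear Plancherel identity of scattering theory (see [TT]), and Lemma 1(iii) is positivity of a density of states. Lemma 2 is modelled on Baernstein's star function. The volume argument in Theorem 2(a) is like that of [HR]. Lemma 3 uses the link between Weyl functions and Bernstein functions known from Krein's theory of strings (see [SSV]).

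### Conventions and two standard facts

Put $\kappa=K/2$. Let $\mathbb C_+$ be the upper half-plane and $P_y$ its Poisson kernel. Functions in $H^\infty(\mathbb C_+)$ are identified with their boundary values. Constants $C$ may depend on $g$ and $K$.

**(W)** A bounded sequence in $H^\infty(\mathbb C_+)$ that tends to $0$ pointwise tends to $0$ weak-$*$ in $L^\infty(\mathbb R)$. Indeed, translates of Poisson kernels span a dense subspace of $L^1$.

**(V)** Let $k_0$ be real and continuous on $[0,\infty)$, with $|k_0(\tau)|\le Ce^{-a\tau}$. Set $\Delta(\lambda)=1-\int_0^\infty k_0e^{-\lambda\tau}d\tau$. Call $k_0$ *admissible* if in $\operatorname{Re}\lambda\ge0$ either

- $\Delta$ has no zero, in which case put $c_0=\lambda_0=0$; or
- $\Delta$ has just one zero $\lambda_0$, which is simple, in which case put $c_0=1/\Delta'(\lambda_0)$.

By the Paley–Wiener theorem [GLS, Chapters 2 and 7], the resolvent $\sum_{n\ge1}k_0^{*n}$ then equals $c_0e^{\lambda_0\tau}+\varrho(\tau)$, where $e^{2\eta\tau}\varrho\in L^1$ for some $\eta\in(0,a/4]$. The resolvent equation reads
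$$\varrho=k_0+k_0*\varrho-\ell,\qquad \ell(\tau)=c_0\int_\tau^\infty k_0(s)e^{\lambda_0(\tau-s)}ds .$$
So if $w$ is bounded on $(-\infty,T]$, and we set $h=w-k_0*w$ and $x=\ell*w$, then
$$w=x+h+\varrho*h,\qquad \dot x=\lambda_0x+c_0h. \tag{1}$$

## 2. A sum rule

With $q=\kappa z$, the point $\zeta=e^{i\theta}$ obeys
$$\dot\zeta=i\omega\zeta+q-\bar q\zeta^2. \tag{2}$$
We study (2) for an arbitrary continuous $q$, for $y=\operatorname{Im}\omega\ge0$ and $|\zeta|\le1$. It is solved by $\zeta=u/v$, where
$$\dot u=i\omega u+qv,\qquad \dot v=\bar qu,\qquad\text{so that}\qquad \frac d{dt}(|v|^2-|u|^2)=2y|u|^2 .$$
Hence the closed disc is invariant, and $v$ never vanishes. Also
$$\frac d{dt}|\zeta|^2=-2y|\zeta|^2+2(1-|\zeta|^2)\operatorname{Re}\bar q\zeta,\qquad\text{so}\qquad \frac d{dt}|\zeta|\le-y|\zeta|+|q|. \tag{3}$$

Let $M_t^\omega$ be the Möbius map $\zeta(0)\mapsto\zeta(t)$. For $s\le t$ write $v(t)=B_{t,s}u(s)+A_{t,s}v(s)$. The coefficients are entire in $\omega$. For $y\ge 0$ we have $A+B\zeta\ne0$ on the closed disc, so $|B|<|A|$.

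**Lemma 1.** *Let $\gamma(\omega)=T^{-1}\log|A_{T,0}(\omega)|$ for $\operatorname{Im}\omega\ge0$.*

*(i) Every solution of (2) in the closed disc satisfies $\operatorname{Re}\int_0^T\bar q\zeta\,dt\le T\gamma(\omega)+\log2$.*

*(ii) The function $\gamma$ is nonnegative, bounded, harmonic and smooth up to $\mathbb R$, and $\int_{\mathbb R}\gamma=\frac\pi T\int_0^T|q|^2dt$.*

*(iii) $\partial_y\gamma\ge-1/2$.*

*Proof.* Since $\dot v/v=\bar q\zeta$, the left side of (i) equals $\log|A+B\zeta(0)|\le\log(2|A|)$.

Now take $(u,v)(0)=(0,1)$ and put $\alpha_0=u/v=M_t^\omega(0)$. Then $|A|=|v(T)|\ge1$ and $T\gamma=\operatorname{Re}\int_0^T\bar q\alpha_0\,dt$. This gives the first assertions of (ii). The formula
$$\alpha_0(t,iy)=\int_0^te^{-y(t-s)}(q-\bar q\alpha_0^2)\,ds$$
shows that $y\alpha_0(t,iy)\to q(t)$ boundedly as $y\to\infty$, for $t>0$. On the other hand, Poisson's formula and monotone convergence give $y\gamma(iy)\to\pi^{-1}\int\gamma$. This proves (ii).

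By variation of constants, $\partial_\omega A_{T,0}=i\int_0^TB_{T,t}u(t)\,dt$. Moreover $A_{T,0}=B_{T,t}u(t)+A_{T,t}v(t)$ for every $t$. The ratio $\xi(t)=B_{T,t}u(t)/(A_{T,t}v(t))$ has modulus less than $1$, so
$$T\partial_y\gamma=-\int_0^T\operatorname{Re}\frac{\xi}{1+\xi}\,dt\ge-\frac T2.\qquad\square$$

Apply the lemma with $q=\kappa z$ and integrate (i) against $\mu_0$. Every solution of the Kuramoto equation, finite or kinetic, then satisfies
$$\kappa\bar R_T^2\le\int\gamma\,d\nu+\frac{\log2}T,\qquad S:=\int_{\mathbb R}\gamma=\pi\kappa^2\bar R_T^2. \tag{4}$$

**Lemma 2.** *Let $\gamma\ge0$ be bounded and harmonic in $\mathbb C_+$ and smooth up to $\mathbb R$. Suppose $\partial_y\gamma\ge-1/2$ and $\int\gamma=\pi b^2/4$, with $b\ge0$. If $g$ is unimodal, then $\int\gamma g\le b\Psi(b)/2$.*

*Proof.* Let $\gamma^\circ=\frac12\operatorname{Re}(\sqrt{b^2-\omega^2}+i\omega)$, the Poisson extension of $\frac12\sqrt{(b^2-x^2)_+}$. It has the same integral as $\gamma$, and $\partial_y\gamma^\circ=-1/2$ on $(-b,b)$. The function
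$$V(x,y)=\int_{-x}^x(\gamma-\gamma^\circ)(s+iy)\,ds$$
is harmonic in the quadrant $x,y>0$ and continuous on its closure. We have $V(0,y)=0$, and $V(x,0)\le0$ for $x\ge b$.

Moreover $V=\int(\gamma-\gamma^\circ)(s)\,(H(s)-H(0))\,ds$ with $H=P_y*1_{[-x,x]}$. By dominated convergence, $V\to0$ as $x+y\to\infty$.

So a positive maximum of $V$ would be attained at a point $(x,0)$ with $0<x<b$. There $\partial_yV\ge0$, contradicting Hopf's lemma. Hence $V(x,0)\le0$ for all $x$. Since $g$ is a positive mixture of the functions $1_{[-x,x]}$, we get $\int\gamma g\le\int\gamma^\circ g=b\Psi(b)/2$. $\square$

## 3. Proofs of Theorems 1 and 2

### Proof of Theorem 1

We have $\int\gamma g\le\|g\|_\infty S=(K/K_c)\kappa\bar R_T^2$, so (4) gives the integral bound. The function $z$ is uniformly continuous, because
$$|z(t+h)-z(t)|\le\int\min\{2,(|\omega|+K)|h|\}\,g\,d\omega .$$
Hence $R\to0$.

*Weak convergence.* Fix $k\ge1$ and a bounded function $\psi(\omega)$. Expand $M_t^\omega(\zeta)^k=\sum_nc_n(t,\omega)\zeta^n$. The $c_n$ are holomorphic in $\omega$ and bounded by $1$. By (3), they tend to $0$ in $\mathbb C_+$ as $t\to\infty$. The $\omega$-marginal of $e^{in\theta}\mu_0$ has a density of modulus at most $g$. So (W) gives, for each $\rho<1$,
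$$\int\psi(\omega)\,M_t^\omega(\rho e^{i\theta})^k\,d\mu_0\to0 .$$

For real $\omega$ the linear flow preserves $|v|^2-|u|^2$. Hence $|A|^2-|B|^2=1$ and $|(M_t^\omega)'|\le(|A|-|B|)^{-2}\le4|A|^2$ on the disc. Replacing $\rho$ by $1$ therefore changes the last integral by at most
$$\|\psi\|_\infty\int\min\{2,\,4k(1-\rho)|A_{t,0}|^2\}\,g\,d\omega .$$
This tends to $0$ as $\rho\to1$, uniformly in $t$, because $\int\log|A_{t,0}|\,d\omega\le\pi\int_0^\infty|q|^2<\infty$. Thus $\int\psi e^{ik\theta}d\mu_t\to0$.

*Exponential decay.* In $z(t)=\iint M_t^\omega(e^{i\theta})f_0$, shift the contour to $\operatorname{Im}\omega=a$. On that line (3) gives $|\zeta(t)|\le b(t)$ for a function $b(t)\to0$. Duhamel's formula for (2) yields
$$z=\kappa\hat g*z+h,\qquad |h(t)|\le Ce^{-at}+C\int_0^te^{-a(t-s)}b(s)^2|z(s)|\,ds ,$$
where $z$ is extended by zero to $t<0$ and constants may now depend on $f_0$.

The kernel $\kappa\hat g$ is $O(e^{-a\tau})$. For $\operatorname{Re}\lambda\ge0$, the real part of its Laplace transform is $\pi\kappa$ times a Poisson integral of $g$, so it is at most $K/K_c<1$. Hence (1) holds with $x=0$. In the norm $\sup_{[0,T]}e^{\eta t}|\cdot|$ we obtain
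$$\|z\|\le C+C\|b^2z\|\le C'+\tfrac12\|z\|,$$
with $C'$ independent of $T$. $\square$

### Proof of Theorem 2

Let $\gamma_y=P_y*\gamma$ and $h_y=\gamma_y-\gamma_{3y}$. By Lemma 1(iii), $\gamma\le\gamma_{2y}+y$. We have $\|h_y\|_1\le2S$. Plancherel's theorem and the inequality $(e^{-s}-e^{-3s})^2\le1-e^{-2s}$ give
$$\|h_y\|_2^2\le\int\gamma(\gamma-\gamma_{2y})\le yS .$$
By interpolation, $\|h_y\|_{4/3}\le\sqrt2\,y^{1/4}S^{3/4}$.

Put $y_k=2^k/N$ and $F_k=P_{y_k}*(\nu-g)$. Telescoping gives $\gamma_{2/N}=\sum_{k\ge0}P_{y_k}*h_{y_k}$. Therefore (4) and Hölder's inequality imply
$$\kappa\bar R_T^2\le\int\gamma_{2/N}\,g+Y_NN^{-1/4}S^{3/4}+\frac1N+\frac{\log2}T,\qquad Y_N=\sqrt2\sum_{k\ge0}2^{k/4}\|F_k\|_4. \tag{5}$$

The variable $Y_N$ depends only on the frequencies. Each $F_k(x)$ is a centred mean of $N$ independent copies of $P_{y_k}(x-\omega_1)\le1/(\pi y_k)$. The fourth-moment formula for such means gives
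$$\mathbb EF_k(x)^4\le\frac{3\,(P_{y_k}*g)(x)^2}{(\pi Ny_k)^2}+\frac{16\,(P_{y_k}*g)(x)}{(\pi Ny_k)^3}.$$
Hence $\mathbb E\|F_k\|_4^4\le C4^{-k}$, and $\mathbb EY_N^4\le C$ by Minkowski's inequality.

(a) The first term on the right of (5) is at most $(K/K_c)\kappa\bar R_T^2$. Young's inequality, applied to the second term, gives the upper bound with $Z_N=C(1+Y_N^4)$.

The vector field on $\mathbb T^N$ has divergence $K(1-NR^2)$. So the Jacobian of the flow is $J_T=\exp(KT(1-N\bar R_T^2))$, and its mean over $\mathbb T^N$ is $1$. By Markov's inequality and Borel–Cantelli, almost every initial point has $J_n\le n^2$ for all large integers $n$. The lower bound follows.

(b) Lemma 2 applies to $\gamma_{2/N}$ with $b=K\bar R_T$. Since $S\le\pi\kappa^2$, (5) becomes
$$\bar R_T^2-\bar R_T\Psi(K\bar R_T)\le C\big(Y_NN^{-1/4}+N^{-1}+T^{-1}\big).$$
The left side is a continuous function of $\bar R_T$, positive on $(r(K),1]$. This proves the claim. For kinetic solutions use (4) in place of (5). $\square$

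## 4. The reduced equation and a comparison principle

From now on $g\in\mathcal G$. For $F\in H^\infty(\mathbb C_+)$ put $\langle F\rangle=\int Fg\,d\omega$. Shifting the contour for each Gaussian in the mixture expresses $\langle F\rangle$ as an integral against a finite complex measure on the line $\operatorname{Im}\omega=a$. In particular,
$$|\langle F\rangle|\le C\sup_{\operatorname{Im}\omega=a}|F|. \tag{6}$$

The function $\hat g$ is positive, strictly decreasing and $O(e^{-a\tau})$ on $[0,\infty)$. Hence $\int_0^\infty\hat g(\tau)e^{-x\tau}\sin(\xi\tau)\,d\tau\ne0$ for $x\ge0$ and $\xi\ne0$. So for $k_0=\kappa\hat g$, all zeros of $\Delta$ in $\operatorname{Re}\lambda\ge0$ are real. On $[0,\infty)$ we have $\Delta'>0$ and $\Delta(0)=1-K/K_c$. Thus $\kappa\hat g$ is always admissible. There is no zero if $K<K_c$, and $\lambda_0>0$ if $K>K_c$.

### Fading memory

An *input* is a continuous function $q$ with $|q|\le\kappa$, defined on $(-\infty,T]$ or on $\mathbb R$. Let $\zeta_1,\zeta_2$ solve (2) with inputs $q_1,q_2$. Then
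$$\frac d{dt}(\zeta_1-\zeta_2)=(i\omega-\bar q_1\zeta_1-\bar q_2\zeta_2)(\zeta_1-\zeta_2)+(q_1-q_2)-(\bar q_1-\bar q_2)\zeta_1\zeta_2. \tag{7}$$

Let $y>0$, and let $\zeta$ be a solution in the closed disc on $[s,t]$. By (3), $E=1-|\zeta|^2$ satisfies $\dot E\ge2y-2(y+\kappa)E$. So $E\ge c(y)>0$ after time $s+1$. Also $\dot E/E\ge-2\operatorname{Re}\bar q\zeta$. Therefore $-\int_s^t\operatorname{Re}\bar q\zeta\le C(y)$, and
$$\Big|\exp\int_s^t(i\omega-\bar q_1\zeta_1-\bar q_2\zeta_2)\Big|\le C(y)e^{-y(t-s)}. \tag{8}$$
The constant is locally uniform in $y$ and $K$.

By (7) and (8), solutions started at time $t_0$ converge as $t_0\to-\infty$. The limit $\alpha[q](t,\omega)$ is the unique solution that lies in the closed disc for all past times. It is holomorphic in $\omega\in\mathbb C_+$, with $|\alpha|<1$. Set $X[q](t)=\langle\alpha[q](t,\cdot)\rangle$. Then $X[e^{i\phi}q]=e^{i\phi}X[q]$, and
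$$|X[q_1](t)-X[q_2](t)|\le C\sup_{\operatorname{Im}\omega=a}|\alpha[q_1]-\alpha[q_2]|(t)\le C\int_{-\infty}^te^{-a(t-s)}|q_1-q_2|\,ds. \tag{9}$$
Since $|\dot\alpha|\le|\omega|+2\kappa$, all the functions $X[q]$ have a common modulus of continuity.

The *reduced equation* is
$$q=\kappa X[q]. \tag{10}$$
For a constant $c>0$ we have
$$\alpha[c]=\beta_c:=\frac{i\omega+\sqrt{4c^2-\omega^2}}{2c},\qquad X[c]=\Psi(2c).$$
Thus the constant solutions of (10) are $0$ and the elements of
$$\mathcal S=\{c\in\mathbb C:|c|=q_*\},\qquad q_*=\kappa r(K).$$
For $c>0$, the difference $\kappa\Psi(2c)-c$ has the sign of $q_*-c$.

### Two scalar kernels

Put $F^*(\omega)=\overline{F(-\bar\omega)}$. Since $g$ is even, $\langle F^*\rangle=\overline{\langle F\rangle}$. Also $\alpha[\bar q]=\alpha[q]^*$. Applying (7) to the pair $q,\bar q$ gives
$$\operatorname{Im}X[q](t)=\int_{-\infty}^tk_q^\perp(t,s)\operatorname{Im}q(s)\,ds,\qquad k_q^\perp(t,s)=\Big\langle(1+\alpha\alpha^*)(s)\,e^{\int_s^t(i\omega-\bar q\alpha-q\alpha^*)}\Big\rangle. \tag{11}$$
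This kernel is real, and it is unchanged when $q$ is multiplied by a constant phase.

For real $q$ define
$$k_q^\parallel(t,s)=\Big\langle(1-\alpha(s)^2)\,e^{\int_s^t(i\omega-2q\alpha)}\Big\rangle .$$
By (7), (8) and dominated convergence, this is the kernel of the derivative of $X$ in real directions. So for real inputs $q_0,q_1$,
$$X[q_1](t)-X[q_0](t)=\int_{-\infty}^t\Big(\int_0^1k^\parallel_{q_0+u(q_1-q_0)}(t,s)\,du\Big)(q_1-q_0)(s)\,ds. \tag{12}$$

For constant inputs both kernels depend only on $t-s$. For $q=0$ both equal $\hat g(t-s)$. Both have the following continuity property.

**(C)** For every $\varepsilon>0$ there are $L,\delta>0$ such that, if $c$ is constant and $|q-c|\le\delta$ on $[t-L,t]$, then
$$|k_q(t,s)-k_c(t-s)|\le\varepsilon e^{-a(t-s)/2}\quad\text{for all }s\le t .$$

For large $t-s$ this follows from (6) and (8). For bounded $t-s$ it follows from (9).

The next lemma is the step that allows arbitrary coupling. An individual oscillator does not respond monotonically to the field, but the Gaussian average does.

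**Lemma 3 (comparison principle).** *For every real input, $k_q^\parallel\ge0$. Hence $q_0\le q_1$ implies $X[q_0]\le X[q_1]$.*

*For constant $c>0$ we also have $k_c^\perp\ge0$ and $\int_0^\infty k_c^\perp=\Psi(2c)/c$.*

*Proof.* We use two observations.

First, let $F\in H^\infty(\mathbb C_+)$, and suppose that $F(i\sqrt\lambda)/\sqrt\lambda$ is completely monotone in $\lambda>0$. Then $\langle F\rangle\ge0$. Indeed, by Poisson's formula,
$$\int_0^\infty e^{-\lambda\sigma}\Big(\int F(\omega)e^{-\sigma\omega^2}d\omega\Big)d\sigma=\int\frac{F(\omega)}{\lambda+\omega^2}\,d\omega=\frac{\pi F(i\sqrt\lambda)}{\sqrt\lambda}.$$
The inner integral is continuous in $\sigma$. By Bernstein's theorem and uniqueness of Laplace transforms, it is nonnegative for every $\sigma>0$.

Second, let $w$ be holomorphic in $\mathbb C_+$, with positive real part, and real on the imaginary axis. The Herglotz representation gives $b\ge0$ and a positive measure $n$ such that, with $y=\sqrt\lambda$,
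$$\frac{w(iy)}y=b+\int\frac{n(dx)}{x^2+\lambda},\qquad y\,w(iy)=b\lambda+\int\frac{\lambda\,n(dx)}{x^2+\lambda}.$$
The first function is completely monotone in $\lambda$. The second is a Bernstein function: it is nonnegative with completely monotone derivative. For real $q$, the function $\alpha$ is real on the imaginary axis and $|\alpha|<1$. So this observation applies to $w=1\pm\alpha^2$ and to $w=(1+\alpha^2)/(1-\alpha^2)$.

At $\omega=iy$, equation (2) reads $\dot\alpha=-y\alpha+q(1-\alpha^2)$. Hence
$$\frac d{dt}\log(1-\alpha^2)=\frac{2y\alpha^2}{1-\alpha^2}-2q\alpha .$$
If $F$ is the function inside the brackets defining $k^\parallel_q(t,s)$, it follows that
$$\frac{F(iy)}y=\frac{1-\alpha(t)^2}{y}\,\exp\Big(-\int_s^ty\,\frac{1+\alpha(u)^2}{1-\alpha(u)^2}\,du\Big).$$
The first factor is completely monotone in $\lambda$. The integral is a Bernstein function, so the exponential is completely monotone as well [SSV, Chapter 3]. Products of completely monotone functions are completely monotone. Thus $k_q^\parallel\ge0$, and (12) gives the comparison statement.

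For $k_c^\perp(\tau)$ the corresponding function is $y^{-1}(1+\beta_c^2)e^{-\tau\sqrt{4c^2+\lambda}}$. It is completely monotone for the same reasons. Finally, $\beta_c(2c\beta_c-i\omega)=c(1+\beta_c^2)$, so $\int_0^\infty k_c^\perp=\langle\beta_c\rangle/c$. $\square$

In particular, for $K>K_c$ the kernel $\kappa k^\perp_{q_*}$ is an exponentially decaying probability density. It is therefore admissible, with a simple zero at $\lambda_0=0$.

## 5. Dynamics of the reduced equation

**Lemma 4.** *Let $k_0$ be admissible. There is $\varepsilon>0$ with the following property. Suppose that $|k(t,s)-k_0(t-s)|\le\varepsilon e^{-a(t-s)/2}$ for $s\le t\le t_0$. Let $w$ be bounded and continuous, with*
$$w(t)=\int_{-\infty}^tk(t,s)w(s)\,ds\qquad(t\le t_0).$$
*If $w$ vanishes at one point, then $w\equiv0$. If $\Delta$ has no zero in $\operatorname{Re}\lambda\ge0$, then $w\equiv0$ in any case.*

*Proof.* Let $w(t_1)=0$, and use the norm $\|w\|=\sup_{t\le t_1}e^{\eta(t-t_1)}|w(t)|$. In (1) we have $\|h\|\le C\varepsilon\|w\|$. Hence $\|w-x\|\le C\varepsilon\|w\|$, and in particular $|x(t_1)|\le C\varepsilon\|w\|$. Now solve for $x$ backwards:
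$$x(t)=e^{-\lambda_0(t_1-t)}x(t_1)-c_0\int_t^{t_1}e^{-\lambda_0(s-t)}h(s)\,ds. \tag{13}$$
Since $\lambda_0\ge0$, this gives $\|x\|\le C\varepsilon\|w\|$. For small $\varepsilon$ it follows that $w=0$ up to $t_1$, and afterwards by Gronwall's lemma.

If $\Delta$ has no zero, then $x=0$, and the bound on $\|w-x\|$ with $t_1=t_0$ suffices. $\square$

**Proposition 5.**

*(a) Let $K_0\ge K_c$. There is $\varepsilon_0>0$ such that the following holds for $|K-K_0|\le\varepsilon_0$. Let $q$ be a nonconstant solution of (10) with $|q|\le\varepsilon_0$ on some half-line $(-\infty,t_0]$. Then $K>K_c$. After a constant rotation, $q$ is real and nondecreasing with $q(-\infty)=0$. If $q$ is defined on $\mathbb R$, then $q(+\infty)=q_*$.*

*(b) Let $K>0$, and put*
$$D(t)=\min_{c\in\mathcal S}\ \sup_{s\le t}e^{s-t}|q(s)-c| .$$
*There is $\varepsilon_1>0$ such that every solution of (10) with $D\le\varepsilon_1$ on its whole domain is a constant in $\mathcal S$.*

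*Proof.* (a) By (C), for small $\varepsilon_0$, Lemma 4 applies on $(-\infty,t_0]$ to $\kappa$ times the kernels in (11) and (12), with $k_0=K_0\hat g/2$.

Rotate so that $q(t_0)$ is real. By (11) and Lemma 4, $\operatorname{Im}q$ vanishes up to $t_0$. It vanishes afterwards by Gronwall's lemma.

For $h>0$ the increment $w_h(t)=q(t)-q(t-h)$ solves a linear equation, by (12). Suppose $q$ takes some value twice on $(-\infty,t_0]$. Then some $w_h$ vanishes identically, so $q$ is periodic. Every other increment then has mean zero, hence has a zero in $(-\infty,t_0]$, hence vanishes identically. So $q$ is constant, which was excluded.

Thus $q$ is strictly monotone on $(-\infty,t_0]$. Replacing $q$ by $-q$ if necessary, assume it is increasing there. By Lemma 3, the equation for $w_h$ has a nonnegative kernel at all times, whatever the size of $q$. Picard iteration from $t_0$ shows that $w_h\ge0$ everywhere. So $q$ is nondecreasing on its whole domain.

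Comparison with the constant input $q(t)$ gives $q(t)\le\kappa\Psi(2q(t))$. Hence the range of $q$ is a nondegenerate interval in $(-\infty,-q_*]\cup[0,q_*]$. By (9), its infimum $q(-\infty)$ is a constant solution, so it lies in $\{0,\pm q_*\}$. This forces $q_*>0$ and $q(-\infty)=0$. If $q$ is defined on $\mathbb R$, then $q(+\infty)$ is a positive constant solution, so it equals $q_*$.

(b) For $K<K_c$, apply the last statement of Lemma 4 to $\operatorname{Im}(e^{i\phi}q)$ for each $\phi$. For $K=K_c$, use (a).

Let $K>K_c$, and take $\varepsilon_1<q_*$ small. By (C) and rotation invariance, Lemma 4 applies to $\kappa k_q^\perp$ with $k_0=\kappa k^\perp_{q_*}$. So after a rotation $q$ is real, with $\inf q>0$. Lemma 3 gives
$$\sup q\le\kappa\Psi(2\sup q),\qquad \inf q\ge\kappa\Psi(2\inf q).$$
Hence $\sup q\le q_*\le\inf q$. $\square$

The Kuramoto equation will satisfy (10) only approximately. Define the *defect* of an input by
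$$d(t)=|q(t)-\kappa X[q](t)| .$$
We use the following compactness property. If the defects of a sequence of inputs tend to $0$ locally uniformly, then a subsequence converges locally uniformly to a solution of (10). This follows from the equicontinuity of the functions $X[q]$ and from (9). The couplings may also vary and converge.

**Lemma 6.**

*(a) Let $K>0$ and $\varepsilon>0$. There is $\delta>0$ such that, if $D(t_0)\le\delta$ and $d\le\delta$ on $[t_0,T]$, then $D\le\varepsilon$ on $[t_0,T]$.*

*(b) Let $K>K_c$, and let $\varepsilon_0<q_*$ be small enough for Proposition 5(a). For each $\varepsilon>0$ there are $\delta,L>0$ with the following property. If*
$$|q|\le\varepsilon_0\text{ on }[t_0-L,t_0],\qquad |q(t_0)|=\varepsilon_0,\qquad d\le\delta\text{ on }[t_0-L,T],$$
*then $D\le\varepsilon$ on $[t_0+L,T]$.*

*(c) If $d(t)\to0$ as $t\to\infty$, and $D\le\varepsilon_1$ for all large $t$, then $D(t)\to0$.*

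*Proof.* (a) We may assume $\varepsilon\le\varepsilon_1$. Take counterexamples with $\delta_n\to0$. Translate time so that $0$ is the first time after $t_0$ at which $D=\varepsilon$, and write $t_0=-\tau_n$.

If a subsequence of $\tau_n$ is bounded, then (9) and Gronwall's lemma give $D(0)\to0$ along it, a contradiction. If $\tau_n\to\infty$, a limit solves (10) on $(-\infty,0]$ with $D\le\varepsilon$ and $D(0)=\varepsilon$. This contradicts Proposition 5(b).

(b) Take counterexamples with $t_0=0$, $\delta_n\to0$ and $L_n\to\infty$. A limit solves (10) on $\mathbb R$, with $|q|\le\varepsilon_0$ for $t\le0$ and $|q(0)|=\varepsilon_0$. It is not constant, since $0<\varepsilon_0<q_*$. By Proposition 5(a), it satisfies $D(t)\to0$. So at some fixed time, (a) applies to all counterexamples with $n$ large, a contradiction.

(c) By Proposition 5(b), every limit of translates $q(t_n+\cdot)$ with $t_n\to\infty$ is a constant in $\mathcal S$. $\square$

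## 6. Escape from incoherence

Let $K>K_c$, let $\lambda_0>0$ be the zero associated with $\kappa\hat g$, and put $\lambda_1=\lambda_0/2$. Let $\Phi_s$ be the flow of $d\theta/ds=-\sin\theta$.

Call a solution $\mu_t$ of the Kuramoto equation *$\varepsilon$-incoherent* on an interval if, for all $t$ in that interval and all $\tau\in[0,1/\varepsilon]$,
$$R(t)\le\varepsilon,\qquad\Big|\int e^{i\omega\tau}d\mu_t-\hat g(\tau)\Big|\le\varepsilon,\qquad\Big|\int e^{2i\theta+i\omega\tau}d\mu_t\Big|\le\varepsilon .$$
Empirical measures are allowed here.

**Lemma 7.** *There are $\varepsilon_2,C>0$ with the following property. Let $T\ge1$, and let $\mu$ be $\varepsilon_2$-incoherent on $[0,T]$. Let $\mu'$ be the solution with datum $(\Phi_s)_\#\mu_0$, where $|s|\le\varepsilon_2$. If its order parameter satisfies $|z'|\le\varepsilon_2$ on $[0,T]$, then $|s|\le Ce^{-\lambda_1T}$.*

*Proof.* Write $\varepsilon=\varepsilon_2$. All constants below are independent of small $\varepsilon$ and of $T$. Let $\Theta$ and $\Theta'$ be the characteristics of the two solutions starting from $(\theta,\omega)$ and $(\Phi_s\theta,\omega)$. Put
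$$\vartheta=\Theta'-\Theta,\qquad w=z'-z,\qquad \Lambda=|s|+\sup_{[0,T]}e^{-\lambda_1t}|w(t)|,\qquad b(t)=\Lambda e^{\lambda_1t},$$
and extend $w$ by zero to $t<0$.

We have $\dot\vartheta=K\operatorname{Im}(we^{-i\Theta})+O(\varepsilon|\vartheta|)$ and $\vartheta(0)=-s\sin\theta+O(s^2)$. Gronwall's lemma gives $|\vartheta|\le Cb$. Consequently,
$$\vartheta(t)=\operatorname{Im}(se^{-i\Theta(0)})+K\int_0^t\operatorname{Im}\big(w(u)e^{-i\Theta(u)}\big)du+O(\varepsilon b(t)),$$
$$w(t)=i\int e^{i\Theta(t)}\vartheta(t)\,d\mu_0+O(b(t)^2).$$

Since $\Theta(t)=\Theta(u)+\omega(t-u)+O(\varepsilon(t-u))$, incoherence at time $u$ gives, for every $\xi\in\mathbb C$,
$$2i\int e^{i\Theta(t)}\operatorname{Im}\big(\xi e^{-i\Theta(u)}\big)d\mu_0=\xi\,\hat g(t-u)+O\big(\varepsilon(1+t-u)|\xi|\big).$$
For $t-u>1/\varepsilon$ this bound is trivial.

It follows that $h=w-\kappa\hat g*w$ satisfies $h-s\hat g/2=O(\varepsilon b+b^2)$. The same difference is also $O(\varepsilon)$, because $|w|\le2\varepsilon$ and $|s|\le\varepsilon$. Since $\min(b^2,\varepsilon)\le\sqrt\varepsilon\,b$, we conclude that
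$$|h(t)-s\hat g(t)/2|\le C\sqrt\varepsilon\,\Lambda e^{\lambda_1t}\qquad(0\le t\le T). \tag{14}$$

Now use (1), and (13) with $t_1=T$. The function $x=\ell*w$ is bounded by a constant, so
$$\Lambda\le C|s|+C\sqrt\varepsilon\,\Lambda+Ce^{-\lambda_1T}.$$
Since $x(0)=0$, (13) also gives $|\int_0^Te^{-\lambda_0u}h(u)\,du|\le Ce^{-\lambda_0T}$. By (14) and the positivity of $\hat g$,
$$|s|\le C\sqrt\varepsilon\,\Lambda+Ce^{-\lambda_0T}.$$
For small $\varepsilon$ these two inequalities prove the lemma. $\square$

## 7. Proof of Theorem 3

**Reduction.** For $f_0\in\mathcal P$ put $q=\kappa z$, and extend it by $q(0)$ to negative times. Let $\alpha=\alpha[q]$ and $k\ge1$. The function $\omega\mapsto M_t^\omega(e^{i\theta})^k-\alpha(t,\omega)^k$ is holomorphic and bounded by $2$. By (7) and (8), it is at most $kC(y)e^{-yt}$ on $\operatorname{Im}\omega=y$. So for bounded $\psi(\omega)$, Poisson's formula gives
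$$\Big|\iint\psi e^{ik\theta}f(t)-\int\psi\,\alpha(t)^kg\Big|\le2\|\psi f_0-P_y*(\psi f_0)\|_1+kC(y)\|\psi\|_\infty e^{-yt}, \tag{15}$$
where the convolution is in $\omega$. Letting $t\to\infty$ and then $y\to0$ shows that the left side tends to $0$. In particular,
$$d(t)\le\delta_{f_0}(t):=\kappa\inf_{y>0}\big(2\|f_0-P_y*f_0\|_1+C(y)e^{-yt}\big).$$
The function $\delta_{f_0}(t)$ decreases to $0$ as $t\to\infty$, and it is Lipschitz in $f_0\in L^1$.

The $k$-th $\theta$-moment of $f_*$ is $\beta_{q_*}^kg$ (see [DFG]). So (7), (8), (W) and (15) have two consequences. If $q\to0$, then $f_0\in\mathcal I$. If $K>K_c$ and $D\to0$, then the convergence stated in Theorem 3(a) holds. For $K>K_c$ define
$$\mathcal L=\{f_0\in\mathcal P:\ D(t)\to0\}.$$

By Gronwall's lemma, on bounded time intervals $z$, the characteristics and their $\theta$-derivatives depend continuously on $f_0\in L^1$, in both time directions. In particular the time-$t$ map is a homeomorphism of $\mathcal P$.

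**The set $\mathcal L$ is open.** Take $\delta$ from Lemma 6(a) with $\varepsilon=\varepsilon_1$. For $f_0\in\mathcal L$ choose $t_1$ with $D(t_1)<\delta$ and $\delta_{f_0}(t_1)<\delta$. These inequalities persist for nearby data. By Lemma 6(a) and (c), those data lie in $\mathcal L$.

**The set $\mathcal I\cup\mathcal L$ is open.** Fix $\varepsilon_0\le\kappa\varepsilon_2$ as in Lemma 6(b), and take the corresponding $\delta,L$ for $\varepsilon=\varepsilon_1$. For $f_0\in\mathcal I$ and any large $t_1$, we have $|q|<\varepsilon_0$ on $[t_1-L,t_1]$ and $\delta_{f_0}(t_1-L)<\delta$. These inequalities persist for nearby data. For such data there are two cases.

- If $|q|$ reaches $\varepsilon_0$ after $t_1$, the datum lies in $\mathcal L$, by Lemma 6(b) and (c).
- Otherwise every limit of translates of $q$ solves (10) on $\mathbb R$ and is bounded by $\varepsilon_0<q_*$. By Proposition 5(a) it is zero. So the datum lies in $\mathcal I$.

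**The inclusion $\mathcal I\subset\partial\mathcal L$.** Let $f_0\in\mathcal I$. Choose $t_1$ as above, so large that the solution is $\varepsilon_2$-incoherent on $[t_1,\infty)$. Let $f^s$ be the solution with $f^s(t_1)=(\Phi_s)_\#f(t_1)$. Then $f^s(0)\to f_0$ in $L^1$ as $s\to0$. For small $s\ne0$, Lemma 7 with $T\to\infty$ excludes the second case above. Hence $f^s(0)\in\mathcal L$. This proves (a).

**Part (b).** First let $K=K_c$, and let $q$ solve (10) on $\mathbb R$. Apply Lemma 1(i) to $\alpha[q]$ on $[-T,0]$, pass to boundary values, and integrate against $g$. This gives (4) on that interval, with $R=|q|/\kappa$. As in Theorem 2(b), Lemma 2 shows that the mean of $|q|^2$ over $[-T,0]$ tends to $0$.

Since $q$ is uniformly continuous, it follows that $\liminf_{t\to-\infty}D(t)=0$. Lemma 6(a) then gives $q\equiv0$. Applying this to limits of translates of any kinetic solution proves that $\mathcal I=\mathcal P$.

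Now take $\varepsilon_0$ from Proposition 5(a) with $K_0=K_c$. For $K>K_c$ close enough to $K_c$, every solution of (10) on $\mathbb R$ satisfies $|q|\le\varepsilon_0$. Otherwise compactness would produce a nonzero solution on $\mathbb R$ at $K_c$. By Proposition 5(a), every nonzero solution on $\mathbb R$ therefore has $D(t)\to0$ as $t\to+\infty$.

Let $f_0\notin\mathcal I$. Some limit of translates of its input is nonzero, so $\liminf_{t\to\infty}D(t)=0$. By Lemma 6(a) and (c), $f_0\in\mathcal L$. $\square$

## 8. Proof of Theorem 4

Put $T=N^\chi$. For a prescribed field $q$ on $[0,T]$ with $|q|\le\kappa$, let $\Theta^q(t;\theta,\omega)$ solve $\dot\Theta=\omega+2\operatorname{Im}(qe^{-i\Theta})$ with $\Theta(0)=\theta$. Define
$$G_k^q(t,\tau)=\frac1N\sum_je^{ik\Theta^q(t;\theta_j(0),\omega_j)+i\omega_j\tau},\qquad k=0,1,2 .$$
For deterministic $q$, the mean value property gives
$$\mathbb EG_k^q(t,\tau)=\langle\alpha_0(t)^ke^{i\omega\tau}\rangle\quad(\tau\ge0),\qquad \alpha_0(t)=M_t^\omega(0).$$

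With probability tending to $1$, we have $N^{-1}\sum|\omega_j|^p\le1+\int|\omega|^pg$. We work on this event. Since $\min(2,x)\le2x^p$, all the $G_k^q$ and their expectations are $p$-Hölder in $(t,\tau)$, with a deterministic constant $H$ independent of $N$ and $q$. In particular, the true field $\kappa z$ belongs to the set $\mathcal Q$ of fields bounded by $\kappa$ with Hölder constant $\kappa H$.

**Step 1: a uniform law of large numbers.** We claim that for fixed $\tau_0$,
$$\sup\big\{|G_k^q-\mathbb EG_k^q|(t,\tau):\ q\in\mathcal Q,\ t\le T,\ 0\le\tau\le\tau_0,\ k\le2\big\}\to0\quad\text{in probability}. \tag{16}$$

Fix $\delta>0$ and put $h=\delta/T$. Discretizing time and values shows that $\mathcal Q$ has an $h/2$-net, in the supremum norm, whose cardinality has logarithm at most
$$C_\delta T^{1+1/p}\log T=o(N).$$

Let $\tilde q$ be a net point within $h/2$ of $q$. By scalar comparison, both $\Theta^q(t;\theta,\omega)$ and $\Theta^{\tilde q}(t;\theta,\omega)$ lie between $\Theta^{\tilde q}(t;\theta,\omega-h)$ and $\Theta^{\tilde q}(t;\theta,\omega+h)$. So the summands of $G_k^q$ and $G_k^{\tilde q}$ differ by at most $2W$, where
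$$W=\min\{1,\ \Theta^{\tilde q}(t;\theta,\omega+h)-\Theta^{\tilde q}(t;\theta,\omega-h)\}.$$
The integral of this difference over $\omega$ telescopes:
$$\int_{-\Omega}^\Omega W\,d\omega\le\int_{-h}^h\big(\Theta^{\tilde q}(t;\theta,\Omega+x)-\Theta^{\tilde q}(t;\theta,-\Omega+x)\big)dx\le4h(\Omega+K)T .$$
Therefore
$$\mathbb EW\le4\delta(\Omega+K)\|g\|_\infty+\int_{|\omega|>\Omega}g .$$
This is as small as we wish if $\Omega$ is chosen large and then $\delta$ small.

Apply Hoeffding's inequality to the empirical mean of $W$ and to $G_k^{\tilde q}$, for every net point and every $(t,\tau)$ in a grid of mesh $\delta$. The probability that any of these differs from its expectation by more than $\delta$ is at most $e^{o(N)-c\delta^2N}$. Hölder continuity handles the points off the grid. This proves (16).

**Step 2: the defect is small.** Since (16) is uniform in $q$, it applies to the true field $q=\kappa z$. With $k=1$ and $\tau=0$ it gives
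$$\sup_{[0,T]}|z-\langle\alpha_0\rangle|\to0\quad\text{in probability}.$$
In particular $q(0)\to0$ in probability.

Extend $q$ by $q(0)$ to negative times. By (3), (7) and (8), $|\alpha[q]-\alpha_0|\le C|q(0)|$ on $\operatorname{Im}\omega=a$ for $t\ge0$. For $t<0$, (9) gives $d\le C|q(0)|$. Hence
$$\sup_{t\le T}d(t)\to0\quad\text{in probability}.$$
If $K\le K_c$, then $D(0)=|q(0)|$, and Lemma 6(a) completes the proof.

**Step 3: escape in logarithmic time.** Let $K>K_c$ and $T_1=(2/\lambda_1)\log N$. Let $\mathcal E_i$ be the event that the solution with initial phases $\Phi_{i/N}\theta_j(0)$ is $\varepsilon_2$-incoherent on $[0,T_1]$.

By Lemma 7, for large $N$ the events $\mathcal E_i$ with $0\le i<N^{1/4}$ are pairwise disjoint. Indeed, distinct parameters $i/N$ differ by at least $1/N$, while $Ce^{-\lambda_1T_1}=CN^{-2}$.

The image of the uniform law under $\Phi_s$ has relative density $1+O(s)$, whose square has mean $1+O(s^2)$. For $s\le N^{-3/4}$, the product law is therefore within total variation distance
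$$\big((1+O(s^2))^N-1\big)^{1/2}=O(N^{-1/4})$$
of the uniform law on $\mathbb T^N$. Hence $\mathbb P(\mathcal E_i)\ge\mathbb P(\mathcal E_0)-CN^{-1/4}$. Summing over $i$ gives $\mathbb P(\mathcal E_0)\le CN^{-1/4}$.

If $|q|\le\varepsilon_0$ on $[0,T_1]$, then (3) and (6) give $|\langle\alpha_0^2e^{i\omega\tau}\rangle|\le C\varepsilon_0^2$ on that interval, for all $\tau\ge0$. Fix $\varepsilon_0$ small enough for Lemma 6(b), with $\varepsilon_0\le\kappa\varepsilon_2$ and $C\varepsilon_0^2\le\varepsilon_2/2$. By (16),
$$\mathbb P\big(|q|<\varepsilon_0\text{ on }[0,T_1]\big)\le\mathbb P(\mathcal E_0)+o(1)\to0 .$$

**Step 4: saturation.** With probability tending to $1$, $|q|$ first reaches $\varepsilon_0$ at some time $t_0\in[0,T_1]$. By Step 2 and Lemma 6(b), with probability tending to $1$ we then have $D\le\kappa\varepsilon$ on $[t_0+L,T]$, where $L$ does not depend on $N$. Since $\kappa|R-r(K)|\le D$, the theorem follows with $C=6/\lambda_0$. $\square$
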